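\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\Ca}{{\mathcal C}}
\newcommand{\Da}{{\mathcal D}}
\newcommand{\Ka}{{\mathcal K}}
\newcommand{\Oa}{{\mathcal O}}
\newcommand{\Sa}{{\mathcal S}}
\newcommand{\Ta}{{\mathcal T}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tub}{tub}
\DeclareMathOperator{\Res}{Res}

\newtheorem*{problem}{Problem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
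\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large Amoebas and the Convergence of Gromov--Witten Potentials
of Toric Calabi--Yau Threefolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
We determine the domain of convergence of the genus zero Gromov--Witten
potential of every smooth semi-projective toric Calabi--Yau threefold. A
K\"ahler class on such a threefold is a function on the lattice points of a
polygon. It lies in the domain exactly when it, and all nearby classes, extend
to convex functions $\sigma$ on the polygon with $\det D^2\sigma\geq\pi^2$.
The potentials of all higher genera converge on the same domain.

We show that the mirror map has a holomorphic inverse on the whole tube over
this domain, and that the corresponding mirror curves are smooth. Inside the
K\"ahler cone, the boundary of the domain is made of the K\"ahler parameters
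of singular Harnack curves. As an application, all the potentials converge as
soon as every compact toric curve has area greater than $\sqrt3\,\pi$, a bound
that does not depend on the threefold.
\end{abstract}

\section{Introduction}

The generating series of Gromov--Witten invariants of a Calabi--Yau threefold
are formal power series in the exponentiated areas of curves. Mirror symmetry
predicts that they converge and suggests how far. For the quintic, Candelas,
de la Ossa, Green and Parkes \cite{CDGP} related the growth of the genus zero
invariants to the value of the mirror map at the conifold point. Bershadsky,
Cecotti, Ooguri and Vafa \cite{BCOV} argued that the same value governs every
genus. In several parameters, Aspinwall, Greene and Morrison \cite{AGM}
studied the resulting corrections to the boundary of the K\"ahler cone. For
toric Calabi--Yau threefolds the mirror is a curve \cite{CKYZ}. In
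one-parameter examples of this kind, the conifold value and the growth of the
invariants were investigated by Klemm and Zaslow \cite{KZ} and by Doran and
Kerr \cite{DK}.

The general convergence theorems are local. They give convergence in some
unspecified neighborhood of the large radius limit. In genus zero this follows
from the mirror theorem \cite{Giv}, \cite{CCIT}. For higher genus, see Coates
and Iritani \cite{CI} and the proofs of the remodeling conjecture \cite{BKMP}
by Eynard and Orantin \cite{EO2} and by Fang, Liu and Zong \cite{FLZ}. In the
{\it algebraic} coordinates of the mirror family, the domains of convergence
of the periods are controlled by the amoeba of the discriminant \cite{GKZ1},
\cite{PST}. The Gromov--Witten series are written in the {\it flat}
coordinates. To pass to these one must invert a transcendental map, and
control the inverse for all values of the B-field at once.

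\begin{problem}
Find the domain of convergence of the Gromov--Witten potentials of a toric
Calabi--Yau threefold.
\end{problem}

A smooth semi-projective toric Calabi--Yau threefold $X$ is given by a
triangulated lattice polygon $\Delta$. Put $A=\Delta\cap\ZZ^2$. A real class
of degree two on $X$ is represented by a vector $\eta\in\RR^A$. Let
$\Ca\subset\RR^A$ be the open K\"ahler cone, and let $\Ka$ be the interior of
the set
\[
\{\,\sigma|_A \;:\; \sigma:\Delta\to\RR \text{ continuous and convex},\
\det D^2\sigma\geq\pi^2 \text{ almost everywhere}\,\}.
\]
Denote by $\Da_g$ the interior of the set of $\eta$ for which the genus $g$
potential $\sum_d N_{g,d}\,e^{-\langle\eta,d\rangle}$ converges absolutely.

\begin{mainthm}
We have $\Da_0=\Ka\cap\Ca$, and $\Da_g\supset\Ka\cap\Ca$ for all $g$.
\end{mainthm}

Thus $\Ka\cap\Ca$ is the largest open set on which all the potentials
converge. There is no restriction on the number of K\"ahler parameters or of
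compact divisors. We do not prove that an individual potential of genus
$g\geq1$ diverges outside this set.

The proof rests on the theory of amoebas. Passare and Rullg{\aa}rd \cite{PR}
showed that the averages of $\log f$ over the tori lying above the complement
of the amoeba of $f$ are hypergeometric functions of the coefficients. These
functions are the flat coordinates; for the relation with Mahler measure, see
\cite{St2}, \cite{DK}. They also bounded the Monge--Amp\`ere measure of the
Ronkin function from below. The extremal curves for their bound are
Mikhalkin's Harnack curves \cite{Mi}, \cite{MR}, and for these
$\det D^2\sigma=\pi^2$ is the equation of the dimer surface tension of Kenyon,
Okounkov and Sheffield \cite{KOS}. We use the bound as an a priori estimate.
By a comparison argument, no component of the complement of the amoeba can
disappear while the real parts of the flat coordinates stay in $\Ka$, whatever
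the imaginary parts are. This makes the mirror map proper.

The paper is arranged as follows. Section \ref{sec:review} collects the
background. In section \ref{sec:cont} we show that the mirror map is
biholomorphic over $\Ka$ (theorem \ref{thm:biholo}) and that the mirror curves
over $\Ka\cap\Ca$ are nondegenerate (theorem \ref{thm:smooth}). In section
\ref{sec:gw} we deduce convergence in all genera (theorem \ref{thm:conv}),
identify the boundary (proposition \ref{prop:boundary}), and give explicit
bounds (corollary \ref{cor:uniform}). The last step, theorem \ref{thm:sharp},
shows that the genus zero potential converges on no larger domain.

\section{Toric Threefolds, GKZ Systems and Amoebas}\label{sec:review}

\subsection{Generalities about Toric Calabi--Yau Threefolds}

Let $\Delta\subset\RR^2$ be a two-dimensional convex lattice polygon with
interior $\Delta^\circ$. The set $A=\Delta\cap\ZZ^2$ consists of $p$ interior
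points and $b$ boundary points. For $m\in A$ put $\bar m=(m,1)$, and let
\[
\LL=\Big\{d\in\ZZ^A:\sum_m d_m\bar m=0\Big\}.
\]
Fix a regular unimodular triangulation $\Ta$ of $\Delta$. The cones over its
triangles form the fan of a smooth semi-projective toric Calabi--Yau threefold
$X$, with toric divisors $D_m$, $m\in A$. We have $H_2(X,\ZZ)=\LL$, with
$d_m=D_m\cdot d$.

The compact toric curves correspond to the interior edges of $\Ta$. If such an
edge $e$ has endpoints $n_1,n_2$ and opposite vertices $n_3,n_4$, we number the
endpoints so that
\begin{equation}\label{eq:circuit}
n_3+n_4+k_e\,n_1-(k_e+2)\,n_2=0,\qquad k_e\geq-1 .
\end{equation}
This relation is the class $d_e\in\LL$ of the curve, whose normal bundle is
$\Oa(k_e)\oplus\Oa(-2-k_e)$. The {\bf K\"ahler cone} is
\[
\Ca=\{\eta\in\RR^A:\langle\eta,d_e\rangle>0\text{ for all }e\}.
\]
It consists of the $\eta$ whose piecewise affine extension $\varphi_\eta$ to
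$\Delta$ is strictly convex with respect to $\Ta$. We say that a statement
holds {\bf deep in} $\Ca$ if it holds on some translate of $\Ca$.

For $d\neq0$, the Gromov--Witten invariant $N_{g,d}\in\QQ$ is defined by
localization with respect to the two-dimensional torus that preserves the
holomorphic volume form. It does not depend on the weights \cite{LLLZ}, and it
is the usual invariant when the moduli space is compact. Put
\[
F_g(t)=\sum_{d\neq0}N_{g,d}\,e^{-\langle t,d\rangle},\qquad t\in\CC^A .
\]
The {\bf domain of convergence} $\Da_g\subset\RR^A$ is the interior of the set
of $\eta=\Re t$ for which the series converges absolutely. It is convex.

For an open convex set $\Omega\subset\RR^A$, the {\bf tube} over $\Omega$ is
$\Omega+i\RR^A$. A holomorphic function on the tube with periods $2\pi i\ZZ^A$
has a unique Laurent expansion in the variables $e^{-t_m}$, and the expansion
converges absolutely on the whole tube. This gives the following criterion.

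\begin{lemma}\label{lem:laurent}
Suppose that $F_g$ converges over a nonempty open subset of $\Omega$, and that
$dF_g$ extends holomorphically to the tube over $\Omega$. Then
$\Omega\subset\Da_g$.
\end{lemma}

\subsection{The Mirror Curve and the GKZ System}\label{sec:gkz}

We identify $a\in\CC^A$ with the Laurent polynomial $f=\sum_m a_mx^m$. Let
$V\subset\CC^A$ be the set where the coefficients at the vertices of $\Delta$
are nonzero. A polynomial $f\in V$ is {\bf nondegenerate} if $f$ and $df$ have
no common zero in $(\CC^*)^2$ and the truncation of $f$ to each side of
$\Delta$ has simple roots. The set $V^\circ$ of these polynomials is the
complement of the zero locus of the principal $A$-determinant $E_A$. We use
two facts from \cite[chapters 1, 9, 10]{GKZ2}.
\begin{itemize}
\item The Newton polytope of $E_A$ is the secondary polytope. Hence
$a\in V^\circ$ when $-\log|a|$ is deep in $\Ca$.
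\item The polynomials with a singular zero in $(\CC^*)^2$ have an irreducible
closure $\nabla$. When $\nabla$ is a hypersurface, its general point is a curve
with exactly one singular point, an ordinary node.
\end{itemize}

For $f\in V^\circ$, the {\bf mirror curve} $C=\{f=0\}\subset(\CC^*)^2$ is a
connected smooth curve $\overline C$ of genus $p$ with $b$ points removed. For
$h\in\CC^A$ the form
\[
\omega_h=\Res\,\frac hf\,\frac{dx_1\wedge dx_2}{x_1x_2}
\]
has at most simple poles at the punctures, and it vanishes only for
$h\in\CC f$. The holomorphic forms on $\overline C$ are the $\omega_h$ with $h$
supported in $\Delta^\circ$. Put $Y=(\CC^*)^2\setminus C$. The Leray tube map
gives an exact sequence with rational coefficients
\[
0\to H_1(C)\xrightarrow{\ \tub\ }H_2(Y)\to H_2((\CC^*)^2).
\]
For $\Gamma\in H_2(Y)$ we write
\[
\Pi_\Gamma(h)=\frac1{(2\pi i)^2}\int_\Gamma\frac hf\,
\frac{dx_1\wedge dx_2}{x_1x_2},\qquad\text{so that}\qquad
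\Pi_{\tub\gamma}(h)=\frac1{2\pi i}\int_\gamma\omega_h .
\]
If $C$ acquires an ordinary node at $z$, with vanishing cycle $\delta$, then
the Morse lemma gives
\begin{equation}\label{eq:vanperiod}
\Big(\int_\delta\omega_h\Big)^2\longrightarrow
\frac{4\pi^2\,h(z)^2}{\det\big(x_i\partial_i\,x_j\partial_j f\big)(z)} .
\end{equation}

We now recall the mirror theorem. Regard the $D_m$ as equivariant classes for
the full three-dimensional torus. They form a basis of the equivariant
cohomology in degree two. Consider the cohomology-valued $\Gamma$-series (cf.
\cite{St1})
\[
I(a)=\sum_{d\in\LL}\ \prod_{m\in A}
\frac{\Gamma(1+D_m)}{\Gamma(1+D_m+d_m)}\;a_m^{\,d_m+D_m}.
\]
Its component of degree two is $-\sum_m t_mD_m$, where
\begin{equation}\label{eq:mirrormap}
t_m=-\log a_m-\Psi_m(a),\qquad
\Psi_m(a)=\sum_{\substack{d\in\LL,\ d_m<0\\ d_n\geq0\ (n\neq m)}}
\frac{(-1)^{d_m+1}(-d_m-1)!}{\prod_{n\neq m}d_n!}\;a^d .
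\end{equation}
This is the {\bf mirror map}.

\begin{thm}[\cite{Giv}, \cite{CCIT}]\label{thm:mirror}
Modulo classes of degree at least six,
\[
I(a)=e^{-\sum t_mD_m}\Big(1+\sum_{d\neq0}e^{-\langle t,d\rangle}\,
{\rm ev}_*[\overline M_{0,1}(X,d)]^{\rm vir}\Big).
\]
Both sides converge when $-\log|a|$ is deep in $\Ca$.
\end{thm}

\begin{proposition}\label{prop:gkz}
Near a point $a$ with $-\log|a|$ deep in $\Ca$, the following hold.
\begin{enumerate}
\item As functions of $a$, the derivatives $\partial F_0/\partial t_m$ can be
continued analytically along every path in $V^\circ$.
\item For each locally constant class $\Gamma\in H_2(Y)$ there is a function
$\Phi_\Gamma$ with $\partial\Phi_\Gamma/\partial a_n=\Pi_\Gamma(x^n)$ for all
$n$. It is the sum of a polynomial in $t$ and a linear combination of the
$\partial F_0/\partial t_m$ with constant coefficients.
\end{enumerate}
\end{proposition}

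\begin{proof}
The GKZ system with parameter zero is given by the operators
$\partial^{d_+}-\partial^{d_-}$, $d\in\LL$, and the three Euler operators
$\sum_m\bar m\,a_m\partial_m$. Over $V^\circ$ their symbols have no common zero
outside the zero section. Since $A$ has a unimodular triangulation, the rank of
the system is the normalized area of $\Delta$ \cite{GKZ1}, \cite{Ad}.

The series $I$ is killed by the operators of the first kind. The Euler
operators multiply it by classes of degree two, so their cubes kill the
components of $I$ of degree at most four. Replacing the Euler operators by
their cubes does not change the common zeros of the symbols. Hence these
components, and in particular the $t_m$, continue along all paths in
$V^\circ$. Pair the component of degree four with $D_m$ by localization, at a
general Calabi--Yau value of the weights. By theorem \ref{thm:mirror} and the
divisor equation, the result is $-\partial F_0/\partial t_m$ plus a polynomial
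in $t$. This proves part 1.

The form $\sum_n\Pi_\Gamma(x^n)\,da_n$ is closed. Let $\Phi_\Gamma$ be a
primitive. Differentiation under the integral shows that it is killed by all
$\partial^{d_+}-\partial^{d_-}$. The Euler operators send it to periods of the
forms $d\log x_1\wedge d\log x_2$ and $d\log f\wedge d\log x_j$, which are
constant. They send $t_m$ to $-\bar m$. So, after subtraction of a linear
function of $t$, $\Phi_\Gamma$ solves the GKZ system.

The components of the non-equivariant limit of $I$ are solutions. They are
independent, as their leading terms show, and their number $\dim H^*(X)$ is the
normalized area of $\Delta$. So they form a basis. The components of degree
four are obtained by integration over compact toric divisors, and $H^6(X)=0$.
Part 2 now follows from theorem \ref{thm:mirror}.
\end{proof}

\subsection{Amoebas and the Monge--Amp\`ere Operator}

We write $|E|$ for the Lebesgue measure of $E\subset\RR^2$. The
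{\bf Monge--Amp\`ere measure} of a convex function $\sigma$ is
$\MA(\sigma)(E)=|\partial\sigma(E)|$, where $\partial\sigma$ is the
subdifferential. It is weakly continuous under locally uniform convergence.
Its absolutely continuous part has density $\det D^2\sigma$, the Hessian being
defined almost everywhere (see \cite{TW}). Thus $\det D^2\sigma\geq\pi^2$ holds
almost everywhere if and only if $\MA(\sigma)(E)\geq\pi^2|E|$ for all Borel
sets $E$, and this condition passes to locally uniform limits.

\begin{definition}
Let $\Sa\subset\RR^A$ be the set of restrictions to $A$ of the continuous
convex functions $\sigma$ on $\Delta$ with $\det D^2\sigma\geq\pi^2$ almost
everywhere. Let $\Ka$ be the interior of $\Sa$, and put $\Ka_X=\Ka\cap\Ca$.
\end{definition}

\begin{lemma}\label{lem:K}
\
\begin{enumerate}
\item The sets $\Ka$ and $\Ka_X$ are convex, are stable under addition of
$\Ca$, and contain a translate of $\Ca$.
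\item If $k_e\geq1$, then $\langle\eta,d_e\rangle$ has a positive lower bound
on $\Sa$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\sqrt{\det}$ is concave and increasing on positive semidefinite
$2\times2$ matrices. The set $\Sa$ contains the restriction of
$\frac\pi2|y|^2$. This gives part 1.

For part 2, note that $n_2$ is interior to the triangle $n_1n_3n_4$ by
(\ref{eq:circuit}). Subtract an affine function from $\sigma$ so that it
vanishes at the three vertices. Then $\sigma\leq0$ on the triangle, and
$\sigma(n_2)=-\epsilon$ with $\epsilon=\langle\eta,d_e\rangle/(k_e+2)$. By
convexity $\sigma=O(\epsilon)$ on the triangle. Hence the subgradients of
$\sigma$ on a fixed small disc $E$ about $n_2$ are $O(\epsilon)$, and
$\pi^2|E|\leq\MA(\sigma)(E)=O(\epsilon^2)$.
\end{proof}

Let $\Log(x)=(\log|x_1|,\log|x_2|)$. The {\bf amoeba} of $f\in V$ is
$\Log\{f=0\}$. The {\bf Ronkin function} $N_f(u)$ is the average of $\log|f|$
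over the torus $\Log^{-1}(u)$. It is convex. The components of the complement
of the amoeba are convex. On each of them $N_f$ is affine, with gradient a
point $m\in A$ which records the winding numbers of $f$ on the torus. Distinct
components give distinct points \cite{FPT}. We write $E_m$ for the component
with gradient $m$, which may be empty. The essential input is the following
theorem of Passare and Rullg{\aa}rd.

\begin{thm}[{\cite[Theorem 7]{PR}}]\label{thm:PR}
For every Borel subset $E$ of the amoeba of $f$ we have
$|E|\leq\pi^2\MA(N_f)(E)$.
\end{thm}

We use it through the Legendre transform. Put
\[
\sigma_f(y)=\sup_{u\in\RR^2}\big(\langle y,u\rangle-N_f(u)\big)\quad
(y\in\Delta),\qquad \rho(f)=\sigma_f|_A\in\RR^A .
\]

\begin{lemma}\label{lem:sigma}
\
\begin{enumerate}
\item Let $\sigma_f^{\rm tr}$ be the largest convex function on $\Delta$ with
$\sigma_f^{\rm tr}(m)\leq-\log|a_m|$ for all $m$. Then
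$|\sigma_f-\sigma_f^{\rm tr}|\leq c_\Delta$, a constant depending only on
$\Delta$. The function $\sigma_f$ is continuous, and it depends continuously on
$f\in V$ in the uniform norm. The map $\rho:V\to\RR^A$ is proper.
\item On a side of $\Delta$, the function $\sigma_f$ is affine between
consecutive lattice points. Its slopes are the logarithms of the moduli of the
roots of the truncation of $f$ to that side.
\item Let $A_f=\{m:E_m\neq\emptyset\}$. Then $\MA(\sigma_f)(B)\leq\pi^2|B|$ for
all Borel sets $B\subset\Delta^\circ\setminus A_f$.
\item The amoeba has area $\pi^2|\Delta|$ if and only if
$\det D^2\sigma_f\geq\pi^2$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
The logarithmic Mahler measure is continuous on $\CC^A\setminus\{0\}$
\cite{Bo}. Apply this to the polynomials
$f(e^ux)/\max_m|a_m|e^{\langle m,u\rangle}$, which lie in a compact set. It
follows that $N_f(u)-\max_m(\log|a_m|+\langle m,u\rangle)$ is bounded in terms
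of $\Delta$. The normalized polynomials depend continuously on $f\in V$,
uniformly in $u$, because $\max_m\langle m,u\rangle$ is attained at a vertex.
Taking Legendre transforms gives the estimate and the continuous dependence. A
finite lower semicontinuous convex function on a polygon is continuous.
Finally, $\log|a_m|\leq c_\Delta-\sigma_f(m)$ for all $m$, and
$\log|a_m|\geq-c_\Delta-\sigma_f(m)$ at the vertices. So $\rho$ is proper.

For part 2, choose coordinates in which the side lies on the line $y_2=0$ and
$\Delta\subset\{y_2\geq0\}$. As $u_2\to-\infty$, $N_f(u)$ decreases to the
Ronkin function of $f(x_1,0)$. So $\sigma_f$ restricts on the side to the
Legendre transform of that function, which is computed by Jensen's formula.

For part 3, the set $\partial\sigma_f(B)$ lies in the amoeba. Let $E$ be the
set of its points at which $N_f$ is differentiable. Then $E$ has full measure
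in $\partial\sigma_f(B)$, and $\partial N_f(E)\subset B$. Theorem \ref{thm:PR}
gives $|E|\leq\pi^2|B|$.

By the same theorem, the part of the amoeba on which $\nabla N_f$ belongs to
$\partial\Delta\cup A$ has measure zero. So the area of the amoeba equals
$\MA(\sigma_f)(\Delta^\circ\setminus A)$, and part 4 follows from part 3.
\end{proof}

\section{Analytic Continuation of the Inverse\\ Mirror Map}\label{sec:cont}

Let $U\subset V$ be the open set on which all the $E_m$ are nonempty. For
$f\in U$, let $T_m=\Log^{-1}(u)$ for some $u\in E_m$. The function
$\log(f/x^m)$ has a continuous branch on $T_m$. Following \cite{PR}, let
$q_m(f)$ be the exponential of its average over $T_m$. This does not depend on
the branch or on $u$. We obtain a holomorphic map $q:U\to(\CC^*)^A$ which
commutes with complex conjugation and satisfies
\begin{equation}\label{eq:q}
-\log|q_m|=\sigma_f(m),\qquad
\frac{\partial\log q_m}{\partial a_n}=\Pi_{T_m}(x^n).
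\end{equation}
The map $\rho$ is defined on all of $V$, while $q$ is defined only on $U$. Our
first result shows that over $\Ka$ this makes no difference.

\begin{proposition}\label{prop:holes}
If $f\in V$ and $\rho(f)\in\Ka$, then $f\in U$.
\end{proposition}

\begin{proof}
An element of $\Sa$ is convex along each side of $\Delta$, so an element of
$\Ka$ is strictly convex there. By lemma \ref{lem:sigma}, the roots of each
side truncation of $f$ have distinct moduli. In the coordinates used in that
lemma, every lattice point $(j,0)$ of the side therefore gives a circle on
which $f(x_1,0)$ has no zero and has winding number $j$. Taking $|x_2|$ small,
we see that $E_{(j,0)}\neq\emptyset$.

Now let $m$ be an interior lattice point, and suppose that $E_m=\emptyset$.
Since $\rho(f)$ is interior to $\Sa$, there is a continuous convex $\sigma$
with $\det D^2\sigma\geq\pi^2$, with $\sigma=\sigma_f$ on $A\setminus\{m\}$,
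and with $\sigma(m)>\sigma_f(m)$. By part 2 of lemma \ref{lem:sigma},
$\sigma\leq\sigma_f$ on $\partial\Delta$. Choose $R>\max_\Delta|y|$ and put
\[
v(y)=\sigma(y)+\epsilon(|y|^2-R^2),
\]
with $\epsilon>0$ so small that $v(m)>\sigma_f(m)$. The set
$G=\{v>\sigma_f\}$ is open and nonempty, and it lies in
$\Delta^\circ\setminus A_f$.

Let $\ell$ be an affine function supporting $v$ at a point of $G$. Then
$\ell-\sigma_f$ is positive at that point and is nonpositive outside $G$. So
its maximum is attained in $G$, and the slope of $\ell$ belongs to
$\partial\sigma_f(G)$. Hence $\partial v(G)\subset\partial\sigma_f(G)$, and
\[
(\pi^2+4\epsilon^2)|G|\leq\MA(v)(G)\leq\MA(\sigma_f)(G)\leq\pi^2|G| .
\]
This is a contradiction.
\end{proof}

We next compare $q$ with the mirror map. For $\eta\in\Ca$ and $s,R>0$, put
\[
P_s(R)=\{a:\ \big|\log|a_m|+s\eta_m\big|\leq R\text{ for all }m\}.
\]

\begin{lemma}\label{lem:large}
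Fix $\eta\in\Ca$ and $R>0$. For all large $s$ the following hold.
\begin{enumerate}
\item We have $P_s(R)\subset U\cap V^\circ$. On this set $q_m=a_me^{\Psi_m}$,
and $q$ is injective. The $\Psi_m$ tend to zero uniformly as $s\to\infty$.
\item Every $f\in V$ with $\|\rho(f)-s\eta\|_\infty\leq1$ lies in
$P_s(c_\Delta+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $m$ is a vertex of $\Ta$, there are $u\in\RR^2$ and $c>0$ with
\begin{equation}\label{eq:margin}
\eta_n-\eta_m-\langle n-m,u\rangle\geq c\qquad\text{for all }n\neq m .
\end{equation}
On the torus $\Log^{-1}(su)$ we then have $f/(a_mx^m)=1+O(e^{-cs})$. So
$su\in E_m$. Expanding the logarithm and taking the constant term gives the
series $\Psi_m$ of (\ref{eq:mirrormap}), together with the bound
$\Psi_m=O(e^{-cs})$. Apply this bound on $P_s(R+1)$. By the Cauchy estimates,
$\Psi$ is a contraction in the coordinates $\log a$ on the convex set that
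covers $P_s(R)$. Thus $\log a+\Psi$ is injective there. As $\Psi$ is periodic,
$q$ is injective on $P_s(R)$. The inclusion in $V^\circ$ was recalled in
section \ref{sec:gkz}.

In part 2 we have $|\sigma^{\rm tr}_f(m)-s\eta_m|\leq c_\Delta+1$. Suppose that
$\sigma_f^{\rm tr}(m)<-\log|a_m|$. Then $m$ is a convex combination
$\sum\lambda_nn$ of the other points, with
$\sigma_f^{\rm tr}(m)=\sum\lambda_n\sigma_f^{\rm tr}(n)$. For large $s$ this
contradicts (\ref{eq:margin}). So $\sigma_f^{\rm tr}(m)=-\log|a_m|$ for all
$m$.
\end{proof}

\begin{thm}\label{thm:biholo}
The map
\[
q:\ \rho^{-1}(\Ka)\longrightarrow\{q\in(\CC^*)^A:-\log|q|\in\Ka\}
\]
is biholomorphic. In particular, the inverse $a(t)=q^{-1}(e^{-t})$ of the
mirror map is holomorphic, with invertible differential, on the tube over
$\Ka$.
\end{thm}

\begin{proof}
The map is defined by proposition \ref{prop:holes}. It is proper by
(\ref{eq:q}) and the properness of $\rho$. Its fibers are compact analytic
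subsets of an open set in $\CC^A$, so they are finite. The source and the
target are manifolds of the same dimension, and the target is connected. The
source is nonempty, since it contains $P_s(R)$ for large $s$. Hence every
component of the source is a finite branched covering of the target.

By lemma \ref{lem:large}, a point of the target with
$\|\log|q|+s\eta\|_\infty<1$ has at most one preimage when $s$ is large. So
there is one component, and its degree is one.
\end{proof}

\begin{remark}
By \cite{CCLT}, the functions $a_m(t)e^{t_m}$ are the generating series of the
disc counts of a Lagrangian torus fiber in $X$. The theorem shows that these
series converge on all of $\Ka$, which does not depend on $\Ta$.
\end{remark}

The image of the tube over $\Ka$ can contain singular curves. This already
happens at the flop wall of the resolved conifold. To show that it does not
happen over $\Ka_X$, we describe the tori $T_m$ in terms of the curve. For
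$f\in U\cap V^\circ$, let $\Lambda\subset H_1(C)$ be the subspace whose image
under $\tub$ is spanned by the differences $T_m-T_n$.

\begin{lemma}\label{lem:lagr}
Let $f\in U\cap V^\circ$. The subspace $\Lambda$ is isotropic for the
intersection form. The classes $T_m$ are independent in $H_2(Y)$ if and only if
$dq$ is invertible at $f$. In that case $\Lambda^\perp=\Lambda$.
\end{lemma}

\begin{proof}
Take a general path from $E_n$ to $E_m$. Its preimage in $C$ is a compact cycle
whose tube is $\pm(T_m-T_n)$. For two general paths, each crossing contributes
$\pm\deg(\Log|_C)$ to the intersection number of the two cycles. This degree is
zero, because $\Log|_C$ is proper and not surjective. So $\Lambda$ is
isotropic.

If $dq$ is invertible, the $T_m$ are independent by (\ref{eq:q}). Conversely,
suppose that they are independent. Then $\dim\Lambda=p+b-1$, which is the
largest dimension of an isotropic subspace of $H_1(C)$. So
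$\Lambda^\perp=\Lambda$. In particular $\Lambda$ contains the loops around the
punctures, and its image in $H_1(\overline C)$ is Lagrangian. If $dq(h)=0$,
then $\omega_h$ has zero periods on $\Lambda$. It is therefore holomorphic, and
it vanishes by Riemann's bilinear relations. Thus $h\in\CC f$, and
$\Pi_{T_m}(f)=1$ gives $h=0$.
\end{proof}

\begin{thm}\label{thm:smooth}
For $\Re t\in\Ka_X$, the polynomial $a(t)$ is nondegenerate.
\end{thm}

\begin{proof}
The image of the tube over $\Ka_X$ is open, and its side truncations have
simple roots. Suppose that it meets the hypersurface $E_A=0$. Then $\nabla$ is
a hypersurface, and the image contains a general point $a^0=a(t^0)$ of
$\nabla$. The corresponding curve has a single node $z$.

For $a\notin\nabla$ near $a^0$, let $\delta\in H_1(C)$ be the vanishing cycle.
The paths in the proof of lemma \ref{lem:lagr} can be chosen to avoid a
neighborhood of $\Log z$. Hence $\delta\in\Lambda^\perp$. By theorem
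\ref{thm:biholo} and that lemma, $\delta\in\Lambda$. So
\begin{equation}\label{eq:delta}
\tub\delta=\sum_m l_mT_m
\end{equation}
with a constant vector $l\in\QQ^A$. By (\ref{eq:vanperiod}), $l\neq0$.

We integrate a regulator form over (\ref{eq:delta}), as in Deninger's treatment
of Mahler measure \cite{De}. Write $\log x_j=u_j+i\theta_j$ and
$\log f=v+i\phi$, and consider on $Y$ the real form
\[
\varrho=v\,(d\theta_1\wedge d\theta_2-du_1\wedge du_2)
-d\phi\wedge(u_1\,d\theta_2-u_2\,d\theta_1).
\]
It is closed, since
$d\varrho=-\Re(d\log f\wedge d\log x_1\wedge d\log x_2)=0$. For $u\in E_m$,
\[
\int_{T_m}\varrho=4\pi^2\big(N_f(u)-\langle m,u\rangle\big)=-4\pi^2\Re t_m .
\]
Represent $\tub\delta$ by a tube on which $|f|$ is constant. The first term of
$\varrho$ integrates to zero, because the tube bounds in $(\CC^*)^2$. Shrinking
the tube, we obtain
\[
2\pi\,\langle\Re t,l\rangle=\pm\int_\delta(u_1\,d\theta_2-u_2\,d\theta_1).
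\]
As $a$ tends to a point of $\nabla$ near $a^0$, the cycle $\delta$ is
represented by loops whose length tends to zero. So the holomorphic function
$\langle t,l\rangle$ has zero real part on $\nabla$ near $a^0$, and it is
constant there.

In the coordinates $t$, the germ of $\nabla$ is therefore the germ of the
hyperplane $H=\{\langle t-t^0,l\rangle=0\}$. The intersection of $H$ with the
tube over $\Ka_X$ is convex, so $E_A(a(t))$ vanishes on all of it. Put
$\eta=\Re t^0\in\Ca$. Since $\langle\eta,l\rangle=0$, the intersection contains
$t^0+s\eta$ for all $s\geq0$. But $a(t^0+s\eta)$ is nondegenerate for large
$s$, by lemma \ref{lem:large}. This is a contradiction.
\end{proof}

\section{Convergence and Singularities of the\\ Gromov--Witten Potentials}
\label{sec:gw}

\subsection{Convergence in All Genera}

In positive genus we use the closed sector of the remodeling theorem. For an
integer $k$, put $\hat x=\log(x_1x_2^k)$ and $\hat y=\log x_2$. Suppose that
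$d\hat x$ has a pole at every puncture of $C$ and has simple zeros. Given a
Lagrangian subspace of $H_1(\overline C)$, on which the Bergman kernel is
normalized, the topological recursion \cite{EO1} defines free energies
$\check F_g$. Their differentials are finite sums of iterated residues at the
zeros of $d\hat x$. In a holomorphic family with a locally constant Lagrangian
subspace, $d\check F_g$ is thus a holomorphic form on the base for every
$g\geq1$.

\begin{thm}[{\cite{EO2}, \cite[\S4]{FLZ}}]\label{thm:remodel}
Choose coordinates in which a side of $\Delta$ is a coordinate axis, as in
\cite{FLZ}. Take the Lagrangian subspace spanned by the cycles that vanish in
the large radius limit. For a generic integer framing $k$ and every $g\geq1$,
the series $F_g$ converges near that limit. Under the mirror map, $dF_g$ agrees
there with $d\check F_g$, up to sign and a form with constant coefficients in
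$t$.
\end{thm}

The vanishing cycles in this statement lie over the bounded edges of the
tropical curve dual to $\Ta$. They are the preimages of short paths from $E_n$
to $E_m$, where $mn$ is an edge of $\Ta$. So they span the image of $\Lambda$.

\begin{thm}\label{thm:conv}
For every $g\geq0$ we have $\Ka_X\subset\Da_g$.
\end{thm}

\begin{proof}
By theorems \ref{thm:biholo} and \ref{thm:smooth}, the map $a(t)$ sends the
simply connected tube over $\Ka_X$ into $V^\circ$. By proposition
\ref{prop:gkz}, $dF_0$ extends holomorphically to this tube.

Let $g\geq1$. Over the tube we have a family of smooth curves $\overline C$,
with the locally constant Lagrangian subspace given by $\Lambda$. For all but
finitely many $k$, the form $d\hat x$ has a pole at every puncture. Let $Z_k$
be the analytic subset of the tube where it has a multiple zero. The zeros of
$d\hat x$ form the fiber over $-k$ of the nonconstant meromorphic function
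$d\log x_1/d\log x_2$. Hence a given $t$ belongs to only finitely many $Z_k$.

By theorem \ref{thm:remodel}, $dF_g$ extends holomorphically to the complement
of $Z_k$ for generic $k$. These complements cover the tube, and the extensions
agree by the identity theorem. Lemma \ref{lem:laurent} finishes the proof.
\end{proof}

\subsection{Harnack Curves and the Boundary}

We call a real nondegenerate polynomial {\bf Harnack} if it defines a simple
Harnack curve in the sense of Mikhalkin \cite{Mi}. This is a condition on the
topology of the real curve in the real toric surface, relative to the toric
divisors. We need the following known facts.
\begin{enumerate}
\item[(H1)] The Harnack property is preserved along paths of real nondegenerate
polynomials, since the topology is.
\item[(H2)] For $\eta\in\Ca$ and large $s$, the patchworking polynomial
$\sum_m(-1)^{m_1m_2}e^{-s\eta_m}x^m$ is Harnack \cite[Appendix]{Mi}.
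\item[(H3)] A Harnack polynomial belongs to $U$, and its amoeba has area
$\pi^2|\Delta|$ \cite{Mi}, \cite{MR}.
\item[(H4)] Suppose that the amoeba of $f\in V$ has area $\pi^2|\Delta|$. After
rescaling $f$, $x_1$ and $x_2$ by constants, $f$ is real and defines a possibly
singular Harnack curve. Its singular points in $(\CC^*)^2$ are isolated real
nodes, and there are at most $p$ of them \cite{MR} (see also \cite{KO}).
\end{enumerate}

Put $\vartheta_m=\pi m_1m_2$. For $\eta\in\Ka_X$, let $h_\eta$ be the
polynomial $a(\eta+i\vartheta)$. It is real, because $q(h_\eta)$ is real and
$q$ is injective on $\rho^{-1}(\Ka)$. It is nondegenerate by theorem
\ref{thm:smooth}. By lemma \ref{lem:large}, (H1) and (H2), the polynomial
$h_{s\eta}$ is Harnack for large $s$. Since $\Ka_X$ is connected, all the
$h_\eta$ are Harnack.

\begin{proposition}\label{prop:boundary}
Let $\eta^0\in\Ca\cap\partial\Ka$. There is a real analytic arc
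$f_\epsilon\in V$, $0\leq\epsilon<\epsilon_0$, with the following properties.
\begin{enumerate}
\item For $\epsilon>0$ we have $f_\epsilon=h_{\eta(\epsilon)}$ with
$\eta(\epsilon)\in\Ka_X$, and $\eta(\epsilon)\to\eta^0=\rho(f_0)$ as
$\epsilon\to0$.
\item The side truncations of $f_0$ have simple roots, its amoeba has area
$\pi^2|\Delta|$, and the curve $f_0=0$ is singular.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\eta^j\in\Ka_X$ tending to $\eta^0$. Since $\rho$ is proper, we may
assume that $h_{\eta^j}\to f_0\in V$, and then $\rho(f_0)=\eta^0$. The function
$\eta^0\in\Ca$ is strictly convex along the sides of $\Delta$, so the side
truncations of $f_0$ have simple roots. By (H3) and parts 1 and 4 of lemma
\ref{lem:sigma}, the amoeba of $f_0$ has area $\pi^2|\Delta|$.

Let $B\subset V\cap\RR^A$ be a small ball about $f_0$ with $\rho(B)\subset\Ca$.
The semialgebraic set $B\cap V^\circ$ has finitely many components. Let $W$ be
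one that contains infinitely many $h_{\eta^j}$. By (H1) and (H3), all the
elements of $W$ are Harnack and belong to $U$, and $\rho(W)\subset\Sa$. The
classes $T_m$ are independent at one point of $W$, hence at all points. By
lemma \ref{lem:lagr}, the real map $q|_W$ is a local diffeomorphism, so
$\rho|_W=-\log|q|$ is open. It follows that $\rho(W)\subset\Ka_X$. The signs of
the $q_m$ are constant on $W$, so theorem \ref{thm:biholo} gives
$h=h_{\rho(h)}$ for all $h\in W$.

If $f_0$ were nondegenerate, it would belong to $W$, and $\eta^0$ would belong
to $\Ka$. So the curve $f_0=0$ is singular. The curve selection lemma, applied
to $f_0\in\overline W$, provides the arc.
\end{proof}

\subsection{Explicit Cases}

\begin{example}
Let $X$ be the canonical bundle of $\PP^2$, so that $\Delta$ has vertices
$(1,0)$, $(0,1)$, $(-1,-1)$. Let $d$ be the class of a line. By lemma
\ref{lem:K}, $\Ka_X=\{\langle\eta,d\rangle>t_c\}$ for some $t_c>0$. Up to
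rescaling, the only singular curve is given by
$f_0=x_1+x_2+(x_1x_2)^{-1}-3$. By symmetry $N_{f_0}$ is smallest at the origin,
so proposition \ref{prop:boundary} gives $t_c=3N_{f_0}(0)$. The polynomial
$1+x^3+y^3-3xy$ splits into three linear factors. Hence
\[
t_c=9\,{\rm m}(1+x+y)=2.90759\ldots,
\]
where ${\rm m}$ is the logarithmic Mahler measure. This is the familiar
conifold value \cite{AGM}, \cite{KZ}.
\end{example}

In general, every convex function with $\det D^2\sigma\geq\pi^2$ gives a
sufficient condition for convergence.

\begin{corollary}\label{cor:uniform}
All the $F_g$ converge at $\eta$ if
\begin{equation}\label{eq:suff}
\langle\eta,d_e\rangle>\frac{\pi}{\sqrt3}\,(k_e+2)\qquad
\text{for every interior edge }e.
\end{equation}
In particular, they converge if every compact toric curve has area
$\langle\eta,d_e\rangle>\sqrt3\,\pi$.
\end{corollary}

\begin{proof}
Let $\beta$ be the continuous function that equals
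$\lambda_1\lambda_2+\lambda_1\lambda_3+\lambda_2\lambda_3$ on each triangle of
$\Ta$, where the $\lambda_j$ are the barycentric coordinates. Put
$\sigma=\varphi_\eta-\frac\pi{\sqrt3}\beta$. Then $\sigma|_A=\eta$, and on each
triangle $\sigma$ is convex with $\det D^2\sigma=\pi^2$.

Consider an edge as in (\ref{eq:circuit}), and write $k=k_e$. Let
$\lambda_1,\lambda_2,\lambda_3$ be the coordinates of the triangle $n_1n_2n_3$.
Those of $n_1n_2n_4$ are
\[
\lambda_1-k\lambda_3,\qquad\lambda_2+(k+2)\lambda_3,\qquad-\lambda_3 .
\]
At a point of the edge, the derivative of $\sigma$ with respect to $-\lambda_3$
therefore jumps by
\[
\langle\eta,d_e\rangle+\frac\pi{\sqrt3}\big(k\lambda_1-(k+2)\lambda_2\big)
\ \geq\ \langle\eta,d_e\rangle-\frac\pi{\sqrt3}(k+2)\ >\ 0 .
\]
So $\sigma$ is convex and $\eta\in\Sa$. Condition (\ref{eq:suff}) is open,
hence $\eta\in\Ka_X$, and theorem \ref{thm:conv} applies.

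Now suppose that the smallest area $t_0$ of a compact toric curve exceeds
$\sqrt3\,\pi$. Then (\ref{eq:suff}) is clear for $k\leq1$. For $k\geq2$ the
curve has self-intersection $k$ in the compact toric surface $D_{n_2}$. In the
moment polygon of this surface, place the corresponding side on the horizontal
axis. The two adjacent sides have directions $(0,1)$ and $(-k,1)$, and lattice
lengths at least $t_0$. Hence
$\langle\eta,d_e\rangle\geq kt_0>\frac\pi{\sqrt3}(k+2)$.
\end{proof}

\begin{example}\label{ex:hex}
Let $\Delta$ be the standard triangle dilated by $N$, with its standard
triangulation. Here all $k_e=-1$. For $\eta_m=\kappa(m_1^2+m_1m_2+m_2^2)$,
every compact toric curve has area $\kappa$. By the proof above, $\eta\in\Ka_X$
if $\kappa>\pi/\sqrt3$.

Conversely, suppose that for a fixed $\kappa>0$ and arbitrarily large $N$, the
vector $\eta$ extends to a convex function $\sigma_N$ with
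$\det D^2\sigma_N\geq\pi^2$. The functions $N^{-2}\sigma_N(Ny)$ then converge
locally uniformly in the open triangle to $\kappa(y_1^2+y_1y_2+y_2^2)$. So
$3\kappa^2\geq\pi^2$. In view of theorem \ref{thm:sharp} below, the constant
$\pi/\sqrt3$ in (\ref{eq:suff}) is optimal.
\end{example}

\subsection{The General Case}

It remains to show that the genus zero potential does not converge near any
boundary point of $\Ka_X$. We begin with the boundary points inside the
K\"ahler cone.

\begin{proposition}\label{prop:conifold}
No point $\eta^0\in\Ca\cap\partial\Ka$ belongs to $\Da_0$.
\end{proposition}

\begin{proof}
Suppose that $\eta^0\in\Da_0$, and take the arc $f_\epsilon$ of proposition
\ref{prop:boundary}. By (H4), the curve $f_0=0$ has ordinary nodes
$z_1,\ldots,z_r$ with $1\leq r\leq p$, and no other singularities. Let
$\delta_j$ be the vanishing cycles. Let $\nu_j\geq1$ be the order of vanishing
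at $\epsilon=0$ of the critical value of $f_\epsilon$ near $z_j$.

For a locally constant $\gamma\in H_1(C)$ and $h\in\CC^A$, the
Picard--Lefschetz formula \cite{AGV} gives
\begin{equation}\label{eq:PL}
\int_\gamma\omega_h=\frac{\log\epsilon}{2\pi i}\sum_j\nu_j\,
(\gamma\cdot\delta_j)\int_{\delta_j}\omega_h+(\text{analytic at }\epsilon=0),
\end{equation}
for a suitable sign convention for the intersection form. The periods over the
$\delta_j$ are analytic at $\epsilon=0$. For a vertex $n$ of $\Delta$ we have
$q_n=a_n$, and each $T_m-T_n$ is a tube. So (\ref{eq:q}) and (\ref{eq:PL}) give
$\eta'(\epsilon)=O(|\log\epsilon|)$. Therefore
\begin{equation}\label{eq:holder}
\eta(\epsilon)-\eta^0=O(\epsilon|\log\epsilon|).
\end{equation}

Over the tube over $\Ka_X$, choose locally constant classes
$\alpha_1,\ldots,\alpha_p\in\Lambda$ and $\beta_1,\ldots,\beta_p\in H_1(C)$
that form a symplectic basis of $H_1(\overline C)$. Let $\tau$ be the period
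matrix. It is symmetric, and for every holomorphic form $\omega$ on
$\overline C$ it satisfies
\begin{equation}\label{eq:tau}
\int_{\beta_i}\omega=\sum_k\tau_{ik}\int_{\alpha_k}\omega .
\end{equation}
By proposition \ref{prop:gkz}, (\ref{eq:q}) and analytic continuation,
\[
\Pi_{\tub\beta_i}(h)=-\sum_m\frac{\partial\Phi_{\tub\beta_i}}{\partial t_m}\,
\Pi_{T_m}(h).
\]
If $h$ is supported in $\Delta^\circ$, then $\Pi_{T_n}(h)=0$ for a vertex $n$.
Each $\Pi_{T_m}(h)$ is then a fixed linear combination of the periods of
$\omega_h$ over the $\alpha_k$. So the entries of $\tau$ are linear
combinations, with constant coefficients, of polynomials in $t$ and second
derivatives of $F_0$. Since $\eta^0\in\Da_0$, they are analytic at
$t=\eta^0+i\vartheta$. By (\ref{eq:holder}), along the arc
\[
\tau=\tau^0+O(\epsilon|\log\epsilon|),
\]
with a symmetric matrix $\tau^0$.

Take $\omega=\omega_{x^m}$ for an interior lattice point $m$. By (\ref{eq:PL}),
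its period functional on $H_1(\overline C)$ is
$\chi_0+\chi_1\log\epsilon+O(\epsilon|\log\epsilon|)$, where
\[
\chi_1(\gamma)=\frac1{2\pi i}\sum_j\nu_jP_j\,(\gamma\cdot\delta_j),\qquad
P_j=\chi_0(\delta_j)=\lim_{\epsilon\to0}\int_{\delta_j}\omega .
\]
Substitute these expansions in (\ref{eq:tau}). The error terms tend to zero, so
both $\chi_0$ and $\chi_1$ satisfy
$\chi(\beta_i)=\sum_k\tau^0_{ik}\chi(\alpha_k)$. Since $\tau^0$ is symmetric,
\[
0=\sum_i\big(\chi_0(\alpha_i)\chi_1(\beta_i)-\chi_0(\beta_i)\chi_1(\alpha_i)\big)
=\pm\frac1{2\pi i}\sum_j\nu_jP_j^2 .
\]
On the other hand, the Hessian determinant at an isolated real node is
positive. By (\ref{eq:vanperiod}) and (H4), the numbers $P_j^2$ are positive
multiples of one nonzero complex number. This is a contradiction.
\end{proof}

We can now complete the proof of the main theorem.

\begin{thm}\label{thm:sharp}
For every smooth semi-projective toric Calabi--Yau threefold $X$, the domain of
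convergence of the genus zero potential is $\Da_0=\Ka\cap\Ca$.
\end{thm}

\begin{proof}
By theorem \ref{thm:conv}, the convex open set $\Da_0$ contains $\Ka_X$. If it
is larger, it contains a boundary point $\eta^0$ of $\Ka_X$. By proposition
\ref{prop:conifold}, this point lies on $\partial\Ca$. So
$\langle\eta^0,d\rangle=0$ for a class $d=d_e$ that spans an extremal ray of
the cone of curves. By lemma \ref{lem:K}, $k_e$ is $-1$ or $0$.

A torus-fixed stable map of class $jd$ has its image in the toric curves whose
classes lie on this ray. The class of a toric curve is primitive, so these
curves have class $d$. We can read them off from (\ref{eq:circuit}). If
$k_e=-1$, there is one such curve. If $k_e=0$, there is at most one on each
side of the segment $n_3n_4$, and two such curves are disjoint.

The multiple cover formulas for $\Oa(-1)\oplus\Oa(-1)$ and $\Oa\oplus\Oa(-2)$
with Calabi--Yau weights (see \cite{BP}, \cite{LLLZ}) give $N_{0,jd}=c/j^3$ for
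all $j\geq1$. Here $c=1$ in the first case, and $c=-1$ or $-2$ in the second.
Hence $F_0$ does not converge absolutely when $\langle\eta,d\rangle<0$. Such
points $\eta$ exist in every neighborhood of $\eta^0$, which contradicts
$\eta^0\in\Da_0$.
\end{proof}

\end{document}
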